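\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Np}{\mathrm{N}\mathfrak{p}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Twists of bounded rank do not detect automorphy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $F$ be a number field with adele ring $\A$, and let
$\Pi=\otimes_v\Pi_v$ be an irreducible admissible representation of
$\GL_n(\A)$ whose central character is automorphic and whose Euler product
converges in some half-plane. For a cuspidal automorphic representation
$\tau$ of $\GL_r(\A)$, let $\Lambda(s,\Pi\times\tau)$ be the product of the
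local Rankin--Selberg factors over all places, and $L(s,\Pi\times\tau)$ the
product over the finite places. One calls $\Lambda(s,\Pi\times\tau)$
\emph{nice} if it and $\Lambda(s,\wt\Pi\times\wt\tau)$ extend to entire
functions, bounded in vertical strips, with
\begin{align}\label{fe}
\Lambda(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)
\Lambda(1-s,\wt\Pi\times\wt\tau).
\end{align}

A converse theorem deduces that $\Pi$ is automorphic if its twists of rank
$r\le m$ are nice. One may take $m=1$ for $n=2$, by Jacquet and Langlands
\cite{JL}, and for $n=3$, by Jacquet, Piatetski-Shapiro and Shalika
\cite{JPSS}. Cogdell and Piatetski-Shapiro \cite{CPS1,CPS2} proved that
$m=n-2$ suffices for all $n\ge3$, and Jacquet conjectured that
$m=\lfloor n/2\rfloor$ does. An example of Piatetski-Shapiro shows that
characters alone do not suffice for $n\ge4$, but that example differs from
an automorphic representation at only finitely many places. Cogdell and
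Piatetski-Shapiro conjectured that nothing worse can happen: if all twists
of $\Pi$ by characters are nice, then $\Pi$ should agree with an automorphic
representation at almost every place. We refer to the last section of
\cite{CPS2} for both conjectures. The second would give the weak tensor
product lift from $\GL_r\times\GL_{r'}$ to $\GL_{rr'}$ for all $r$ and $r'$.

We show that this second conjecture fails over every number field, and that
it cannot be repaired by allowing twists of any bounded rank. Put
$\kappa=1/(m^2+3)$, and write $\lambda_\Pi(\p)$ for the sum of the Satake
parameters of $\Pi$ at a prime $\p$.

\begin{theorem}\label{mainthm}
Let $F$ be a number field and $m\ge1$. For every $n\ge n_0(F,m)$ there is a
continuum of irreducible admissible representations $\Pi$ of $\GL_n(\A)$
with the following properties.
\begin{enumerate}
\item At every place, $\Pi_v$ is spherical, tempered and self-dual, with
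trivial central character.
\item $\Lambda(s,\Pi\times\tau)$ is nice for every cuspidal automorphic
representation $\tau$ of $\GL_r(\A)$ and every $r\le m$.
\item $\lambda_\Pi(\p)\ll \Np^{-\kappa/2}$.
\item No automorphic representation agrees with $\Pi$ at all but finitely
many places.
\end{enumerate}
\end{theorem}

\noindent Thus the rank of the twists needed in a converse theorem for
$\GL_n$ tends to infinity with $n$, even if the conclusion is only required
at almost all places. We do not compute $n_0$, and the theorem does not
conflict with Jacquet's conjecture.

The theorem is unconditional. In particular we assume neither the Ramanujan
conjecture for $\tau$ nor any zero-free region for Rankin--Selberg
$L$-functions. In their place we use the two principles behind Linnik's
theorem on the least prime in a progression. One is a log-free zero density
estimate, which Pascadi and Thorner \cite{PT} proved in the required
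generality, following Brumley, Thorner and Zaman \cite{BTZ}. The other is
the Deuring--Heilbronn phenomenon. We prove the form we need in the last
section, by the power sum method of Tur\'an and of Lagarias, Montgomery and
Odlyzko \cite{LMO}. For earlier uses of power sums and zero repulsion for
Rankin--Selberg $L$-functions, see \cite{BTZ,HT,Th}. The idea of adjusting
an Euler product range by range to prescribe its analytic behaviour is
familiar from the theory of Helson zeta functions \cite{Se}, where no
functional equation is imposed.

The last assertion of the theorem follows from the others.

\begin{lemma}\label{nonaut}
Properties {\rm(1)} and {\rm(3)} imply {\rm(4)}.
\end{lemma}
\proof Suppose that (4) fails. By Langlands \cite{La} there are cuspidal
representations $\pi_i$ whose Satake parameters together are those of $\Pi$
outside a finite set $S$. By (1) their central characters are unitary. Hence
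$L^S(s,\Pi\times\wt\Pi)=\prod_{i,j}L^S(s,\pi_i\times\wt\pi_j)$ has a pole at
$s=1$, since the diagonal factors do \cite{JS} and no factor vanishes there
\cite{Sh}. But by (1) and (3) this Euler product converges absolutely at
$s=1$.
\endproof

All implied constants may depend on $F$ and $m$.

\section{Proof of Theorem \ref{mainthm}}

Let $\F$ be the set of cuspidal representations of $\GL_r(\A)$, $r\le m$,
whose central character is trivial on the diagonally embedded positive
reals. After a shift of $s$, it suffices to prove (2) for $\tau\in\F$. Let
$C(\tau)$ be the analytic conductor, let $a_\tau(\p^\nu)$ be the sum of the
$\nu$th powers of the local roots of $\tau$ at $\p$, and put
$\lambda_\tau(\p)=a_\tau(\p)$. By \cite{LRS,MS} the local roots have modulus
at most $\Np^{1/2-\kappa}$, and the archimedean factor
$\prod_\mu\Gamma_{\mathbb R}(s+\mu)$ has $\Re(\mu)\ge\kappa-\half$.

We use the standard properties of $L(s,\tau\times\wt\sigma)$ for
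$\sigma,\tau\in\F$, as recalled in \cite{PT,ST}. Its only possible pole is a
simple one at $s=1$, which occurs exactly when $\sigma=\tau$. It has no
zeros with $\Re(s)\ge1$. Its analytic conductor at height $t$ is bounded by
a power of $C(\sigma)C(\tau)(2+|t|)$, and the number of nontrivial zeros
with $|\Im(\rho)-t|\le1$ is bounded by a constant times the logarithm of
this quantity. The Hadamard factorization of $L(s,\tau\times\wt\tau)$ gives
\begin{align}\label{RS}
\sum_{\p}\sum_{\nu\ge1}\frac{|a_\tau(\p^\nu)|^2\log\Np}{\Np^{\nu(1+r)}}
\ll \frac1r+\log C(\tau)\qquad(0<r\le1).
\end{align}

We make $\F$ into a graph. An \emph{edge} $e$ from $\sigma$ to $\tau$ is a
zero $\rho_e$ of $L(s,\tau\times\wt\sigma)$ with $\Re(\rho_e)>1-\kappa$. A
multiple zero gives several distinct edges. The conjugate zero gives a
reverse edge $\bar e$ from $\tau$ to $\sigma$. Put
\begin{align*}
\delta(e)=1-\Re(\rho_e),\qquad
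\ell(e)=\max\{1,\log C(\sigma),\log C(\tau),\log(1+|\Im(\rho_e)|)\}.
\end{align*}
The next three lemmas hold with constants $A\ge1$ and $0<\eta\le\kappa/8$
that depend only on $F$ and $m$. The first is Theorem 1.5 and Corollary 1.9
of \cite{PT}. The other two are proved in Section \ref{zeros}.

\begin{lemma}[\bf Zero density]\label{density}
Let $H\ge1$ and $w\ge0$. There are $O(e^{AH})$ representations $\tau\in\F$
with $\log C(\tau)\le H$. The number of edges $e$ from a given $\sigma$
with $\ell(e)\le H$ and $\delta(e)\le w$ is $O(e^{AwH})$.
\end{lemma}

\begin{lemma}[\bf Zero repulsion]\label{repulsion}
Every edge satisfies $\delta(e)\ge\exp(-A\ell(e))$. If $e$ and $e'$ are
distinct edges with the same endpoint and $\ell(e),\ell(e')\le H$, then
\begin{align*}
\delta(e)H\gg\exp(-A\delta(e')H).
\end{align*}
\end{lemma}

Fix a real smooth function $\phi$, supported in $(-1,1)$, with
$\sum_{j\in\mathbb Z}\phi(x-j)^2=1$. For every $N$ we have
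\begin{align}\label{E}
E_j(\zeta):=\int\phi(x-j)e^{\zeta x}\,dx
\ll_N e^{j\Re(\zeta)+|\Re(\zeta)|}(1+|\zeta|)^{-N}.
\end{align}

\begin{lemma}[\bf Explicit formula]\label{explicit}
Let $\sigma,\tau\in\F$ and $j\ge2$, with $\log C(\sigma)\le\eta j$. Put
$\Theta=e^{j\Re(\zeta)+|\Re(\zeta)|}$,
$\mathcal L=j+\log C(\tau)+\log(1+|\Im(\zeta)|)$ and
\begin{align*}
S_j(\tau,\sigma;\zeta)=\sum_\p\lambda_\tau(\p)\overline{\lambda_\sigma(\p)}
\,\Np^{\zeta-1}\phi(\log\Np-j)\log\Np.
\end{align*}
Then $S_j(\tau,\sigma;\zeta)\ll\Theta\sqrt{j\mathcal L}$, and
\begin{align*}
S_j(\tau,\sigma;\zeta)=\mathbf 1_{\tau=\sigma}E_j(\zeta)
-\sum_{e:\,\sigma\to\tau}E_j(\zeta+\rho_e-1)
+O(\Theta\mathcal Le^{-8\eta j}).
\end{align*}
\end{lemma}

Put $a=\half+\frac\kappa2$. We shall choose, in this order, a large integer
$K$ depending only on $F$ and $m$, the number $K'=10^5K$, any sufficiently
large $n$, a large $h_0$, and a large $T$. From now on implied constants may
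also depend on $K$ and $n$, but never on $h_0$ or $T$.

The plan is to solve for the values $\lambda_\Pi(\p)$. When $\log C(\tau)$
is small compared with $j$, the primes of norm about $e^j$ allow us to
prescribe their contribution to $\log L(s,\Pi\times\tau)$. When it is large
we can only estimate that contribution. For large $n$ the gamma factor is so
small on the line $\Re(s)=a$ that such an estimate is enough, and the
functional equations become a fixed point problem for a contraction.

\subsection{A space of unknowns}
Define the height
\begin{align*}
h(\tau,t)=h_0+\log C(\tau)+\log(1+|t|),
\end{align*}
so that $|h(\tau,t)-h(\tau,k)|\le\log(1+|t-k|)$. To record the zeros near
$\Re(s)=1$ in which $\tau$ is involved, put
\begin{align*}
b_\tau(h)=\sup_{e}\ \min\Big(1,\frac h{\ell(e)}\Big)\log\frac1{\delta(e)}.
\end{align*}
The supremum is over all edges ending at $\tau$, however large $\ell(e)$ may
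be, and is zero if there are none. The function $b_\tau(h)$ is
nondecreasing, $b_\tau(h)/h$ is nonincreasing, and $b_\tau(h)\le Ah$ by
Lemma \ref{repulsion}. When $\tau$ and $t$ are understood we write
\begin{align*}
h=h(\tau,t),\qquad \beta=\frac{b_\tau(h)}{Kh},\qquad
\xi=\half(Kh)^{-1/4},\qquad v_\tau(t)=\beta+\xi.
\end{align*}
We take $K\ge6A/\eta$ so large that always $v_\tau(t)\le\eta/4$. As a
function of the height, $v_\tau$ is nonincreasing and $hv_\tau$ is
nondecreasing. Consequently, for real $k$, $0\le j\le Kh(\tau,k)$ and
$0\le u\le1$,
\begin{align}\label{compare}
(v_\tau(t)+u)j\le v_\tau(k)j+Kuh(\tau,t)+2K\log(1+|t-k|).
\end{align}

Let $y=(y_\tau)_{\tau\in\F}$ be a family of bounded holomorphic functions on
the strip $a<\Re(s)<a+\eta$. For integers $j,k$ put
\begin{align}\label{coeff}
y(\tau,j,k)=\frac1{4\pi^2i}\int y_\tau(s)E_j(s-a-ik)\,ds,
\end{align}
the integral being over any vertical line in the strip. Fourier inversion,
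followed by a Fourier series on each interval $|x-j|\le\pi$, gives the
absolutely convergent expansion
\begin{align}\label{expand}
y_\tau(s)=\sum_{j,k}y(\tau,j,k)E_j(ik+a-s).
\end{align}
Call the index $(\tau,j,k)$ \emph{high} if $j\ge Kh(\tau,k)$, and \emph{low}
if $0\le j<Kh(\tau,k)$. Give it the weight
\begin{align*}
W(\tau,j,k)=\exp\big(J^{3/4}+b_\tau(J/K)\big),\qquad
J=\max\{j,Kh(\tau,k)\}.
\end{align*}
Let $\mathcal B$ be the Banach space of families for which
\begin{align*}
\|y\|=\sup_{\tau,s}|y_\tau(s)|
+\sum_{\tau}\sum_{j\ge0}\sum_kW(\tau,j,k)|y(\tau,j,k)|
\end{align*}
is finite. For the rest of this section $\|y\|\le1$.

\subsection{Small conductors}
Fix a high index $(\sigma,j,k)$ and put $H=j/K$. For a path $p$ starting at
$\sigma$, possibly empty, let $\tau_p$ be its endpoint and put
\begin{align*}
\zeta_p=ik+\sum_{e\in p}(\rho_e-1)=-\delta(p)+ik_p,\qquad
h_p=h(\tau_p,k_p).
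\end{align*}
Call $p$ \emph{inner} if $h_{p'}\le H$ for every initial segment $p'$ of
$p$, including $p$ itself. An \emph{exit} is a path $q=pe$, made of an inner
path and one more edge, with $h_q>H$. Every edge of an inner path has
$\ell\le H$, and every edge of an exit $q$ has $\ell\le h_q$.

\begin{lemma}\label{paths}
If $K$ is large enough, then
\begin{align*}
\sum_{p\ \mathrm{inner}}\exp(-j\delta(p)/2)\ll\exp(b_\sigma(H)).
\end{align*}
\end{lemma}
\proof In this proof we consider only edges with $\ell\le H$, and constants
depend only on $F$ and $m$. Call $e$ exceptional if $\delta(e)H<c_0$. By
Lemma \ref{repulsion} we may fix $0<c_0<1$ so that at most one exceptional
edge ends at each vertex. Put $g(\tau)=c_0/(\delta(e)H)$ if such an edge $e$
ends at $\tau$, and $g(\tau)=1$ otherwise. By reversal, at most one
exceptional edge starts at each vertex, and $g$ has the same value at its
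two ends.

If $e$ is not exceptional and ends at $\tau'$, then
$g(\tau')\ll\exp(A\delta(e)H)$ by Lemma \ref{repulsion}. Hence, by Lemma
\ref{density}, the edges that are not exceptional contribute at most $1/4$
to
\begin{align*}
\sum_{\tau'}\sum_{e:\,\tau\to\tau'}\exp(-KH\delta(e)/2)\,g(\tau')
\end{align*}
when $K$ is large. An exceptional edge contributes
$g(\tau)\exp(-Kc_0/(2g(\tau)))$, which is at most $g(\tau)-\half$ if
$Kc_0\ge2$. Whether or not there is one, the whole sum is at most
$g(\tau)-\frac14$. Iterating this inequality bounds the sum over all paths
from $\sigma$ by $4g(\sigma)$, and $g(\sigma)\le\exp(b_\sigma(H))$.
\endproof

We now define
\begin{multline}\label{xdef}
x_\p=\Np^{a-1}\log\Np\sum_{(\sigma,j,k)\ \mathrm{high}}y(\sigma,j,k)\,
\phi(\log\Np-j)\\
\times\sum_{p\ \mathrm{inner}}\overline{\lambda_{\tau_p}(\p)}\,
\Np^{\zeta_p}.
\end{multline}
The empty path will produce the term $(\sigma,j,k)$ of (\ref{expand}). Each
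longer path cancels the contribution of one zero to the explicit formula for
its predecessor. We have $x_\p=0$ unless $\log\Np>Kh_0-1$. Lemma
\ref{paths}, the bound (\ref{RS}) and Minkowski's inequality give
\begin{align}\label{xbound}
x_\p\ll\Np^{-\kappa/2},\qquad \sum_{X\le\Np<2X}|x_\p|^2\ll X^{\kappa},
\end{align}
since the factor $\exp(j^{3/4})$ in the weight absorbs the logarithms. In
particular $|x_\p|<1$ when $h_0$ is large.

Define numbers $\alpha_{1,\p},\dots,\alpha_{n,\p}$ by
\begin{align}\label{satake}
\prod_{i=1}^n(1-\alpha_{i,\p}Z)=1-x_\p Z+(-1)^n(Z^n-x_\p Z^{n-1}).
\end{align}
Their product is $1$, they are permuted by inversion, and
$\sum_i\alpha_{i,\p}^\nu=x_\p^\nu$ for $1\le\nu\le n-2$. Each satisfies
$|\alpha|^{n-1}|\alpha-x_\p|=|1-x_\p\alpha|$. This implies $|\alpha|\le3$,
and also $|\alpha|=1$ if $x_\p$ is real. To obtain a continuum of examples,
fix a prime $\p_0$ and take $h_0$ so large that $x_{\p_0}=0$. At this one
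prime we use in (\ref{satake}), instead of $x_{\p_0}$, an arbitrary fixed
number in $(-1,1)$.

Let $L_\tau(s)$ be the Euler product with
\begin{align}\label{logL}
\log L_\tau(s)=\sum_{\p}\sum_{\nu\ge1}
\frac{a_\tau(\p^\nu)\sum_i\alpha_{i,\p}^\nu}{\nu\,\Np^{\nu s}}
=\sum_\p\frac{x_\p\lambda_\tau(\p)}{\Np^s}+R_\tau(s).
\end{align}
The first sum on the right converges absolutely for $\Re(s)>a$, by
(\ref{RS}) and (\ref{xbound}). We claim that $R_\tau$ converges absolutely
and
\begin{align}\label{Rbound}
R_\tau(s)\ll h(\tau,0)^{1/2}\qquad\text{for }\Re(s)\ge a-\kappa/4.
\end{align}
Indeed, $\p_0$ contributes $O(1)$. For $2\le\nu\le n-2$, the same two bounds
and Cauchy's inequality show that the primes with $X\le\Np<2X$ contribute
\begin{align*}
\ll X^{-(\nu-1)\kappa/2}X^{\kappa/2}X^{-\nu\kappa/4}
\big(h(\tau,0)\log X\big)^{1/2},
\end{align*}
and the exponent of $X$ is at most $-\kappa/2$. For $\nu\ge n-1$ each term
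is $O(\Np^{-\nu\kappa})$, because $|\alpha_{i,\p}|\le\Np^{\kappa/4}$ when
$h_0$ is large. This is summable when $n>1+1/\kappa$.

\subsection{Large conductors}
Put $D_\tau=\log L_\tau-y_\tau$. This is the part of the logarithm that we
do not prescribe. We show that it continues a little way to the left of
$\Re(s)=a$ with a good bound, and further for most $\tau$ and $t$.

\begin{lemma}\label{Dlemma}
The function $D_\tau$ extends holomorphically to $|\Re(s)-a|<\eta$. For
$0\le u\le\eta$, $\Im(s)=t$ and $a-v_\tau(t)-u\le\Re(s)<a+\eta$ we have
\begin{align}\label{Dbound}
D_\tau(s)\ll h^{2/3}\big(1+\Phi_u(\tau,t)\big).
\end{align}
Here $\Phi_u\ge0$ is nondecreasing in $u$, changes by a bounded factor when
$t$ changes by at most $1$, and satisfies $\Phi_0\le1$ and
\begin{align}\label{Phibound}
\sum_\tau\int_{h(\tau,t)\le Y}\Phi_u(\tau,t)\,dt\ll e^{2KuY}\qquad(Y\ge1).
\end{align}
\end{lemma}
\proof Fix a high index $(\sigma,j,k)$, with weight $W$ and $H=j/K$. For an
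inner path $p$ put $\zeta=\zeta_p+a-s$ and
\begin{align*}
X_p(s)=S_j(\tau,\tau_p;\zeta)-\mathbf 1_{\tau=\tau_p}E_j(\zeta)
+\sum_{\substack{e:\,\tau_p\to\tau\\ pe\ \mathrm{inner}}}
E_j(\zeta+\rho_e-1).
\end{align*}
On summing over $p$, the terms $E_j$ cancel except for the one from the
empty path. So (\ref{expand}), (\ref{xdef}) and (\ref{logL}) give
\begin{multline}\label{Dsplit}
D_\tau(s)=R_\tau(s)+\sum_{(\sigma,j,k)\ \mathrm{high}}y(\sigma,j,k)
\sum_{p\ \mathrm{inner}}X_p(s)\\
-\sum_{\substack{j,k\\ j<Kh(\tau,k)}}y(\tau,j,k)E_j(ik+a-s).
\end{multline}

We first estimate $X_p$. In Lemma \ref{explicit} we have
$\mathcal L\ll j+h$ and
\begin{align*}
\Theta\ll\exp\big((v_\tau(t)+u)j-(j-1)\delta(p)\big).
\end{align*}
For any real $k'$, the number of edges $e$ from $\tau_p$ to $\tau$ with
$|k_{pe}-k'|\le1$ is $O(j+h(\tau,k'))$, and $O(j)$ of them give inner paths.
Put $N=K+2$ and $N_1=N+2K$. The two assertions of Lemma \ref{explicit} give
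$X_p\ll\Theta jh^{1/2}$ and
\begin{align*}
X_p\ll\Theta jh\Big(e^{-8\eta j}+\sup_{q=pe}
\frac{\exp(-j\delta(e))}{(1+|t-k_q|)^{3N_1}}\Big),
\end{align*}
where $q$ runs over the exits that extend $p$ and end at $\tau$. Combining
these bounds with exponents $\frac23$ and $\frac13$, we get
\begin{align}\label{Xbound}
X_p\ll\Theta jh^{2/3}\Big(e^{-2\eta j}+\sup_{q=pe}
\frac{\exp(-j\delta(e)/3)}{(1+|t-k_q|)^{N_1}}\Big).
\end{align}

Put $\mu_p=1$ if $p$ is empty, and
$\mu_p=\exp(-b_\sigma(H)-j\delta(p)/2)$ otherwise. Then $\sum_p\mu_p\ll1$ by
Lemma \ref{paths}. The main point is that every exit $q=pe$ ending at $\tau$
satisfies
\begin{align}\label{key}
j\exp\big(v_\tau(k_q)j-(j-1)\delta(p)-j\delta(e)/6\big)\ll W\mu_p.
\end{align}
To see this, choose an edge $z$ ending at $\tau$ that attains the supremum
defining $b_\tau(h_q)$ to within $1$, and put $M=\max\{\ell(z),h_q\}$. Since
$H<h_q$, we have
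\begin{align*}
\exp(v_\tau(k_q)j)\ll\exp(\half j^{3/4})\,\delta(z)^{-H/M}.
\end{align*}
If $q$ consists of the single edge $z$, then $\bar z$ ends at $\sigma$.
Hence $\delta(z)^{-H/M}\le\exp(b_\sigma(H))$, and (\ref{key}) follows.

Otherwise Lemma \ref{repulsion} applies to $z$ or $\bar z$ together with an
edge of $q$. This is clear if $e\ne z$. If $e=z$, then the last edge of $p$
has the same endpoint as $\bar z$. It is not $\bar z$, for then deleting the
last two edges of $q$ would leave an inner path of height $h_q>H$. In both
cases we obtain
\begin{align*}
\delta(z)^{-H/M}\ll M^{H/M}\exp(AH\delta(q))\ll j\exp(j\delta(q)/6),
\end{align*}
using $M\ge H\ge3$ and $K\ge6A$. As $\delta(q)=\delta(p)+\delta(e)$, this
again gives (\ref{key}).

We insert (\ref{key}) into (\ref{Xbound}) and apply (\ref{compare}) with
$k=k_q$. When $\delta(e)\ge6u$, the remaining factor $\exp(-j\delta(e)/6)$
cancels $e^{uj}$, and we use (\ref{compare}) with $u=0$. The term
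$e^{-2\eta j}$ is harmless because $v_\tau(t)+u\le2\eta$. The result is
\begin{align*}
X_p\ll W\mu_p\,h^{2/3}\Big(1+e^{Kuh}
\sum_{\substack{q=pe\\ \delta(e)<6u}}(1+|t-k_q|)^{-N}\Big).
\end{align*}

Next consider the last sum in (\ref{Dsplit}). For a low index we have
$\exp(v_\tau(k)j)\le W(\tau,j,k)$, so (\ref{E}) and (\ref{compare}) give
\begin{align*}
E_j(ik+a-s)\ll W(\tau,j,k)e^{Kuh}(1+|t-k|)^{-N}.
\end{align*}
For $j<0$, integrating on $\Re(s)=a+\eta/2$ in (\ref{coeff}) gives
$y(\tau,j,k)\ll e^{\eta j/2}$. These terms therefore sum to $O(1)$ for
$a-2\eta\le\Re(s)\le a+\eta/4$. Their sum is also $O(1)$ for
$a<\Re(s)<a+\eta$, where it equals $y_\tau$ minus the terms with $j\ge0$.

Together with (\ref{Rbound}), this proves (\ref{Dbound}) with
\begin{multline*}
e^{-Kuh}\Phi_u(\tau,t)=\sum_{\substack{j,k\\(\tau,j,k)\ \mathrm{low}}}
\frac{W(\tau,j,k)|y(\tau,j,k)|}{(1+|t-k|)^{N}}\\
+\sum_{(\sigma,j,k)\ \mathrm{high}}W(\sigma,j,k)|y(\sigma,j,k)|
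\sum_{p\ \mathrm{inner}}
\sum_{\substack{q=pe,\ \tau_q=\tau\\ \delta(e)<6u}}
\frac{\mu_p}{(1+|t-k_q|)^{N}}.
\end{multline*}
Of the stated properties of $\Phi_u$, only (\ref{Phibound}) needs proof. The
low indices contribute $O(e^{KuY})$. For a given inner path $p$ and an
integer $r\ge0$, Lemma \ref{density} shows that there are $O(e^{6Au(Y+r)})$
exits $q=pe$, with any endpoint, such that $\delta(e)<6u$ and $h_q\le Y+r$.
If $h_q>Y+r-1$ and $h(\tau_q,t)\le Y$, then $1+|t-k_q|\ge e^{r-1}$. Hence
the high indices contribute
\begin{align*}
\ll e^{KuY}\sum_{r\ge0}e^{6Au(Y+r)-(N-1)r}\ll e^{2KuY}.
\end{align*}
This proves (\ref{Phibound}). It also shows that our majorants converge
locally uniformly, so (\ref{Dsplit}) provides the holomorphic extension.
\endproof

Let $u_\tau(t)$ be the supremum of those $u\in[0,\eta/2]$ for which
$\Phi_u(\tau,t')\le1$ whenever $|t'-t|\le h$. For such $t'$ we have
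$v_\tau(t')-v_\tau(t)\ll(\log h)/h$, which is at most $\xi/4$ in modulus
when $h_0$ is large. Therefore
\begin{align}\label{box}
D_\tau(w)\ll h^{2/3}\quad\text{if}\quad|\Im(w)-t|\le h,\quad
-\eta<a-\Re(w)\le\beta+\tfrac34\xi+u_\tau(t).
\end{align}

Suppose that $h\le Y$ and $u_\tau(t)<u\le\eta/2$. Then $t$ is within
distance $Y$ of an interval between consecutive integers on which
$\Phi_u\gg1$ and the height is at most $2Y$. By (\ref{Phibound}), such pairs
$(\tau,t)$ have total measure $O(Ye^{4KuY})$. All pairs with $h\le Y$ have
total measure $O(e^{2AY})$. Hence
\begin{align*}
\sum_\tau\int_{Y-1<h\le Y}e^{-K'hu_\tau(t)}\,dt
\ll e^{(2A-K'\eta/2)Y}+Y^2\int_0^{\eta/2}e^{(4K-K')uY}du\ll Y.
\end{align*}
Since all heights are at least $h_0$, summing over $Y$ gives
\begin{align}\label{total}
\sum_\tau\int_{\mathbb R}\exp\big(-h^{3/4}-K'hu_\tau(t)\big)\,dt
\ll\exp(-h_0^{1/2}).
\end{align}

\subsection{The functional equation}
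Let $T_1,\dots,T_n$ consist of $T$ and $-T$, each $\lfloor n/2\rfloor$
times, together with $0$ if $n$ is odd. At each archimedean place we take
$\Pi_v$ to be induced from the characters $|\cdot|_v^{iT_l}$. Write
$L(s,\tau)=\gamma(s,\tau)L(1-s,\wt\tau)$, and put
\begin{align*}
\gamma_\tau(s)=\prod_{l=1}^n\gamma(s+iT_l,\tau).
\end{align*}
This is holomorphic for $|\Re(s)-\half|\le\frac34\kappa$, and
$\gamma_\tau(s)\gamma_{\wt\tau}(1-s)=1$.

In this strip Stirling's formula gives
$|\gamma(s,\tau)|\asymp C(\tau\otimes|\cdot|^{it})^{1/2-\Re(s)}$, where
$t=\Im(s)$. By the normalization of $\F$, the archimedean parameters $\mu$
of $\tau$ satisfy $\sum\Im(\mu)=0$, so one of them has $|\mu+it|\ge|t|$. It
follows that $C(\tau)(1+|t|)$ is bounded by a fixed power of
$C(\tau\otimes|\cdot|^{it})$, up to a constant. Moreover
$|t+T_l|=|t|+T$ for at least $\lfloor n/2\rfloor$ values of $l$. Thus, for
$|\Re(s)-a|\le\eta$, we have $\gamma_\tau(s)\ll(Te^{h-h_0})^{-cn}$ with
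$c=c(F,m)>0$. We require $n\ge4K'/c$. Once $h_0$ has been fixed, we choose
$T$ so large that
\begin{align}\label{gamma}
|\gamma_\tau(s)|\le e^{-4K'h}\qquad\text{for }|\Re(s)-a|\le\eta.
\end{align}

We next truncate $\exp(D_\tau)$. The function
$\mathbf h(s)=h_0+\log C(\tau)+\half\log(4-s^2)$ is holomorphic for
$|\Re(s)|\le1$, where it equals $h+O(1)$. For $-1<\Re(s)<a$ put
\begin{align*}
G_\tau(s)=\frac1{2\pi i}\int_{(a)}
\exp\big(D_\tau(w)+(w-s)^2+(w-s)K'\mathbf h(s)\big)\frac{dw}{w-s}.
\end{align*}
By (\ref{Dbound}) with $u=0$, the integral converges and
\begin{align}\label{Gleft}
G_\tau(s)\ll e^{K'h}\qquad\text{for }0\le\Re(s)\le a-\xi/4.
\end{align}
Moving the line to the right continues $G_\tau$ to $\Re(s)<a+\eta$.

Now let $s=a-d+it$ with $-\eta<d\le\beta+\xi/4$, and write $u=u_\tau(t)$.
Replace the segment $|\Im(w)-t|\le h$ of the line $\Re(w)=a$ by the other
three sides of the rectangle whose left side is
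$\Re(w)=a-\beta-\frac34\xi-u$. The integral over this contour is
$G_\tau(s)-\exp(D_\tau(s))$, by the residue at $w=s$. The parts with
$|\Im(w)-t|\ge h$ contribute $O(e^{-h^2/2})$, and on the left side we use
(\ref{box}). This gives
\begin{align}\label{Gright}
G_\tau(s)-\exp(D_\tau(s))
\ll\exp\big(O(h^{2/3})-(\beta+\tfrac34\xi+u-d)K'h\big).
\end{align}

Define
\begin{align*}
F_\tau(s)=G_\tau(s)+\gamma_\tau(s)G_{\wt\tau}(1-s).
\end{align*}
This is holomorphic for $|\Re(s)-\half|<\frac\kappa2+\eta$, and
\begin{align}\label{Ffe}
F_\tau(s)=\gamma_\tau(s)F_{\wt\tau}(1-s).
\end{align}
Note that $\frac14\xi K'h=12500(Kh)^{3/4}$, which dominates $O(h^{2/3})$
when $h_0$ is large. By (\ref{box}), (\ref{gamma}), (\ref{Gleft}) and
(\ref{Gright}), the function $F_\tau\exp(-D_\tau)$ is close to $1$ for
$-\eta<d\le\beta+\xi/4$. Its principal logarithm
\begin{align*}
\Psi(y)_\tau=\log\big(F_\tau\exp(-D_\tau)\big)
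\end{align*}
is holomorphic there, and
\begin{align}\label{Psibound}
|\Psi(y)_\tau(a-d+it)|\le\exp\big(-(\beta+\half\xi+u-d)K'h\big).
\end{align}

\begin{lemma}\label{contract}
If $h_0$ is large enough, then $\|\Psi(y)\|\le\frac18$ whenever
$\|y\|\le1$.
\end{lemma}
\proof By (\ref{Psibound}), the supremum in the norm is at most
$\exp(-h_0^{3/4})$. It remains to estimate the coefficients (\ref{coeff}) of
$\Psi(y)$.

For a high index we move the contour to $s=a-\beta-\xi/4+it$. This curve is
uniformly Lipschitz, by the monotonicity of $b_\tau(h)$ and $b_\tau(h)/h$.
The same monotonicity, with $j\ge Kh(\tau,k)$, gives
\begin{align*}
b_\tau(j/K)\le\beta j+K\log(1+|t-k|).
\end{align*}
Separating the cases $j\ge16^4Kh$ and $j<16^4Kh$, we also have
\begin{align*}
j^{3/4}\le\xi j/8+16^3(Kh)^{3/4}.
\end{align*}
So by (\ref{E}) and (\ref{Psibound}), the coefficient times its weight is
\begin{align*}
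\ll\int_{\mathbb R}\exp\big(-2h^{3/4}-uK'h-\xi j/8\big)
\frac{dt}{(1+|t-k|)^{3}}.
\end{align*}

For a low index we integrate on $\Re(s)=a$. Here
\begin{align*}
\log W(\tau,j,k)\le(Kh)^{3/4}+\beta Kh+2K\log(1+|t-k|).
\end{align*}
Hence (\ref{Psibound}) with $d=0$ gives the same bound without the term
$\xi j/8$. For each $k$ there are $O(h+\log(1+|t-k|))$ low values of $j$.

On summing over $j$, $k$ and $\tau$, both contributions are bounded by a
constant times the left side of (\ref{total}). This proves the lemma.
\endproof

The numbers $x_\p$ are linear in $y$, and all the series and integrals above
converge boundedly for $\|y\|\le1$. So every value and every coefficient of
$\Psi(y)$ is holomorphic in $y$ along complex lines in the unit ball. Finite
linear combinations of these values and coefficients determine the norm of
$\mathcal B$. By Lemma \ref{contract} and Cauchy's estimate, $\Psi$
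therefore has Lipschitz constant at most $\frac14$ on the ball
$\|y\|\le\half$. It has a unique fixed point $y$ in this ball.

The map $\Psi$ commutes with the isometric involution
$y^*_\tau(s)=\overline{y_{\wt\tau}(\bar s)}$. Indeed, passing to
contragredients conjugates the local roots, the zeros and the gamma factors,
and preserves conductors and the functions $b_\tau$. The involution replaces
$x_\p$ by $\overline{x_\p}$. By uniqueness $y=y^*$, so every $x_\p$ is real
and $|\alpha_{i,\p}|=1$.

Let $\Pi_\p$ be the spherical representation with Satake parameters
$\alpha_{i,\p}$, and let $\Pi=\otimes_v\Pi_v$. Then (1) holds, and (3)
follows from (\ref{xbound}). Each $\Pi_v$ is induced from unitary unramified
characters with trivial product. By the multiplicativity of local factors,
$L(s,\Pi\times\tau)=L_\tau(s)$ and
$\varepsilon(s,\Pi\times\tau)=\prod_l\varepsilon(s+iT_l,\tau)$. Thus
(\ref{fe}) is equivalent to $L_\tau(s)=\gamma_\tau(s)L_{\wt\tau}(1-s)$.

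The equation $y=\Psi(y)$ says that
\begin{align*}
L_\tau(s)=\exp(D_\tau(s)+y_\tau(s))=F_\tau(s)\qquad(a<\Re(s)<a+\eta).
\end{align*}
Hence $L_\tau$ continues holomorphically past the critical line, and
(\ref{Ffe}) gives (\ref{fe}). For $\Re(s)\ge\half$, the function $L_\tau$
has polynomial growth, by (\ref{Gleft}), (\ref{Gright}) and the Euler
product. In that half-plane the archimedean factor has no poles and decays
exponentially in vertical strips. It follows from (\ref{fe}) that
$\Lambda(s,\Pi\times\tau)$ is entire and bounded in vertical strips. This
proves (2), and Lemma \ref{nonaut} gives (4). Finally, $\lambda_\Pi(\p_0)$
was an arbitrary number in $(-1,1)$. This completes the proof of Theorem
\ref{mainthm}.

\section{Zero repulsion and the explicit formula}\label{zeros}

We need two power sum inequalities. The first is Theorem 4.2 of \cite{LMO}.
The second is due to S\'os and Tur\'an, in the form used in \cite{ST}.

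\begin{lemma}[\bf Power sums]\label{power}
Let $z_1,z_2,\dots$ be complex numbers with $|z_i|\le|z_1|$, $z_1\ne0$ and
$\sum|z_i|<\infty$.
\begin{enumerate}
\item There is an integer $k$ with $1\le k\le24\sum_i|z_i|/|z_1|$ such that
$\Re\sum_iz_i^k\ge|z_1|^k/8$.
\item If there are at most $k_0$ numbers $z_i$, then there is an integer $k$
with $k_0\le k\le2k_0$ such that $|\sum_iz_i^k|\ge(|z_1|/50)^k$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma \ref{repulsion}}
Let $e$ and $e'$ run from $\sigma$ and $\sigma'$ to $\tau$, and write
$\rho_e=1-\delta+it_0$. For the first assertion, ignore $e'$ and $\sigma'$
and take $H=\ell(e)$. Let $S$ consist of the primes at which one of these
representations ramifies, together with one further prime $\mathfrak q$ with
$\log\mathrm N\mathfrak q\ll H$. For $\p\notin S$ put
\begin{align*}
f(\p^\nu)=a_\tau(\p^\nu)\Np^{-i\nu t_0}+a_\sigma(\p^\nu).
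\end{align*}
The functions $|f|^2$ and $f\,\overline{a_{\sigma'}}$ are the coefficients
of $-Z'/Z$, with the factor $\log\Np$ removed, for $Z$ equal to
\begin{align*}
Z_1(s)&=L^S(s,\tau\times\wt\tau)L^S(s,\sigma\times\wt\sigma)
L^S(s+it_0,\tau\times\wt\sigma)L^S(s-it_0,\sigma\times\wt\tau),\\
Z_2(s)&=L^S(s+it_0,\tau\times\wt\sigma')L^S(s,\sigma\times\wt\sigma')
\end{align*}
respectively.

We list zeros and poles factor by factor. Each pole $w$ can be matched with
its own zero at $w-\delta$, supplied by $e$ or $\bar e$, as follows. In
$Z_1$, the poles of the first two factors are matched with zeros of the last
two. If $\sigma=\tau$, the poles of the last two are also matched with zeros
of the first two. In $Z_2$, the first factor has a pole when $\sigma'=\tau$,
and it is matched with the zero $\bar e$ of the second. The second factor
has a pole when $\sigma'=\sigma$, and it is matched with the zero $e$ of the
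first. Since $e'\ne e$, the zero $\rho_{e'}-it_0$ of $Z_2$ is left
unmatched.

Let $1/H\le r\le1$ and $s_0=1+r+it_1$ with $t_1\ll e^H$. Put
$z_w=r^2(s_0-w)^{-2}$. For either product, the sum over all zeros satisfies
\begin{align}\label{zsum}
\sum_w|z_w|\ll rH.
\end{align}
Indeed, the nontrivial zeros contribute at most
$r\sum\Re(s_0-w)^{-1}$, which is $O(rH)$ by the Hadamard factorization and
(\ref{RS}). The other zeros come from the gamma factors and the omitted
Euler factors. They lie in $\Re(w)\le1-2\kappa$ and contribute $O(r^2H)$.

For a function $c$ on prime powers and $k\ge1$, write
\begin{align*}
\langle c\rangle_k=\frac{r^{2k}}{(2k-1)!}\sum_{\p\notin S}\sum_{\nu\ge1}
\frac{c(\p^\nu)(\log\Np^\nu)^{2k-1}\log\Np}{\Np^{\nu(1+r)}}.
\end{align*}
Suppose that $c$ is one of our two coefficient functions, multiplied by
$\Np^{-i\nu t_1}$. Differentiating the Hadamard factorization expresses
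$\langle c\rangle_k$ as the sum of $z_w^k$ over poles minus the sum over
zeros. A matched pair contributes $O(k\delta/r)$, so
\begin{align}\label{powerid}
\langle c\rangle_k=-\sum_{w\ \mathrm{unmatched}}z_w^k+O(k\delta/r).
\end{align}

First apply this to $Z_1$ with $t_1=0$. Since $\langle|f|^2\rangle_k\ge0$,
we have $\Re\sum z_w^k\le O(k\delta/r)$. If some unmatched zero has
$|z_w|>400^{-2}$, then Lemma \ref{power}(1) and (\ref{zsum}) give
\begin{align}\label{goal}
\delta/r\ge\exp(-O(rH)).
\end{align}
When $r=1$ there is always such a zero. The Euler factor of
$L(s,\tau\times\wt\tau)$ omitted at $\mathfrak q$ supplies one with
$|\Re(w)|\le1$ and $|\Im(w)|\le\pi/\log2$. This proves the first assertion
of the lemma.

For the second assertion take $r=\max\{\delta(e'),1/H\}$. It suffices to
prove (\ref{goal}), because $\delta H\ge\delta/r$ and
$rH\le1+\delta(e')H$. We may therefore assume that $\delta\le r$ and that
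all unmatched zeros of $Z_1$ have $|z_w|\le400^{-2}$. Then
\begin{align*}
\langle|f|^2\rangle_k\ll k\delta/r+rH\,400^{-2k}.
\end{align*}
The analogue of (\ref{zsum}) for $L^S(s,\sigma'\times\wt\sigma')$ gives
$\langle|a_{\sigma'}|^2\rangle_k\ll rH$. Now apply (\ref{powerid}) to $Z_2$
with $t_1=\Im(\rho_{e'})-t_0$. By Cauchy's inequality, the unmatched zeros
of $Z_2$ satisfy
\begin{align}\label{upper}
\sum_wz_w^k\ll rH\big(400^{-k}+k(\delta/r)^{1/2}\big).
\end{align}
By (\ref{zsum}), this remains true if we keep only the zeros with
$|z_w|>1/400$, and there are $O(rH)$ of these. One of them is
$\rho_{e'}-it_0$, for which $|z_w|\ge1/4$. Apply Lemma \ref{power}(2) with
$k_0$ a large constant multiple of $rH$. For some $k\in[k_0,2k_0]$ the
restricted sum has modulus at least $200^{-k}$. The first term on the right
of (\ref{upper}) is negligible in comparison, and (\ref{goal}) follows.
\qed

\subsection{Proof of Lemma \ref{explicit}}
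The first bound follows from Cauchy's inequality and (\ref{RS}) with
$r=1/j$.

For the second, consider
\begin{align*}
\frac1{2\pi i}\int_{(2)}-\frac{L'}{L}(w,\tau\times\wt\sigma)
E_j(\zeta+w-1)\,dw.
\end{align*}
Move the line to $\Re(w)=b$ and average over
$1-\frac32\kappa\le b\le1-\kappa$. The usual approximation of $L'/L$ by its
polar parts at nearby zeros shows that the new integral contributes
$O(\Theta\mathcal Le^{-\kappa j})$. So do the zeros with
$\Re(\rho)\le1-\kappa$. The other residues give the stated main terms.

The original integral differs from $S_j(\tau,\sigma;\zeta)$ only through
ramified primes and higher prime powers. The ramified primes contribute
$O(\Theta\mathcal Le^{-2\kappa j})$. For the higher powers of the remaining
primes, we shall show that there is $\eta_1>0$ such that
\begin{align}\label{hypH}
\sum_{\nu\ge2}\ \sum_{\Np^\nu\asymp X}|a_\sigma(\p^\nu)|^2\log\Np
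\ll X^{1-\eta_1}\qquad\text{if }C(\sigma)\le X^{\eta_1}.
\end{align}
By Cauchy's inequality and (\ref{RS}) for $\tau$, the lemma then holds with
$\eta=\min\{\kappa/8,\eta_1/16\}$.

We prove (\ref{hypH}) by a power sieve, as in Jiang's work on Hypothesis H
\cite{Ji}. The terms with $\nu>1/\kappa$ contribute
$O(X^{1-\kappa}\log^2X)$, by the bound on the local roots. Fix
$2\le\nu\le1/\kappa$, and let $Y$ be a small fixed power of $X$. Consider
the rational primes $q\equiv1\bmod\nu$ in $[Y,2Y]$ that are unramified in
$F$ and prime to the norm of the conductor of $\sigma$. Their number $P$
satisfies $P\gg Y/\log Y$ for large $X$. For each of them choose a Dirichlet
character $\chi_q$ modulo $q$ of order $\nu$. Then
$\sum_q\chi_q(\Np^\nu)\ge P-1$.

The Dirichlet coefficients $\lambda(\mathfrak n)$ of
$L(s,\sigma\times\wt\sigma)$ are nonnegative, and
$|a_\sigma(\p^\nu)|^2\le\nu\lambda(\p^\nu)$ at unramified primes. Hence, for
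a fixed smooth majorant $V$, the terms of (\ref{hypH}) with this $\nu$ are
\begin{align*}
\ll\frac{\log X}{P^2}\sum_{q,q'}\sum_{\mathfrak n}\lambda(\mathfrak n)
\chi_q\overline{\chi_{q'}}(\mathrm N\mathfrak n)
V\Big(\frac{\mathrm N\mathfrak n}X\Big).
\end{align*}
When $q=q'$, the inner sum is $\ll XC(\sigma)^{O(1)}$. When $q\ne q'$, the
character $\chi=\chi_q\overline{\chi_{q'}}\circ\mathrm N$ is ramified at the
primes above $qq'$, where $\sigma$ is unramified. The associated Dirichlet
series is then the entire function $L(s,(\sigma\otimes\chi)\times\wt\sigma)$.
By the convexity bound, the inner sum is $\ll X^{1/2}(YC(\sigma))^{O(1)}$.
Taking first the exponent of $Y$ and then $\eta_1$ small enough gives
(\ref{hypH}).
\qed

\end{document}
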